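\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\title[Polyhedra are determined by their angles]{Hyperbolic polyhedra and
weighted Delaunay tessellations are determined by their angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a convex polyhedron of finite volume in hyperbolic $3$-space is
determined up to isometry by its combinatorial type and its dihedral angles.
This is the hyperbolic case of Stoker's conjecture. No restriction is placed
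on the angles or on the valences of the vertices. As a consequence,
Springborn's uniqueness theorem for planar weighted Delaunay triangulations
extends to weights of arbitrary sign. The proof uses the infinitesimal rigidity
theorem of Mazzeo and Montcouquiol and a regularized angle map, for which paths
can be lifted without any change of combinatorial type.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Springborn~\cite{Spr} showed that a weighted Delaunay triangulation with
disjoint vertex-circles is determined up to scale by its combinatorial type and
its intersection, cone and boundary angles, and he characterized the data that
occur. In the plane, such a triangulation represents a hyperbolic polyhedron
with one ideal vertex whose other vertices are hyperideal. His proof rests on
the concavity of the volume as a function of the angles. Concavity is lost when
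a weight becomes negative, that is, when a vertex enters hyperbolic space.
Whether polyhedra with such vertices are still determined by their dihedral
angles is the hyperbolic form of a problem of Stoker~\cite{Sto}. It is the
uniqueness half of the general question recalled in \cite[Section~1.3]{Spr}. We
answer it.

\begin{theorem}\label{thm:main}
Let $P$ and $P'$ be convex polyhedra of finite volume in $\HH$. Every
combinatorial equivalence between $P$ and $P'$ that preserves the dihedral
angles is induced by an isometry.
\end{theorem}

For Delaunay tessellations this has the following consequence. The terms are
explained in Section~\ref{sec:delaunay}.

\begin{theorem}\label{thm:delaunay}
A proper weighted Delaunay tessellation of a strictly convex polygon, with real
weights of arbitrary sign, is determined up to similarity by its combinatorial
type, its intersection angles and its boundary angles.
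\end{theorem}

For positive weights this is the uniqueness statement of \cite[Theorem~1]{Spr}
for such polygons. We do not extend the other parts of that theorem. Cone
singularities are not treated, and we give no criterion for existence. A
criterion by linear feasibility is impossible in our generality, because the
angle vectors of the polyhedra of one combinatorial type need not form a convex
set~\cite{Dia}.

The obstacle to a proof by the method of continuity is that edges collapse when
the angles are deformed. We therefore pass to a simple combinatorial type, and
replace the exterior dihedral angles $\theta_e$ by the quantities
$\theta_e l_e^{-\eps}$, where $l_e$ is the edge length and $\eps>0$ is small.
Section~\ref{sec:basics} fixes notation and lists the known results that we
use. In Section~\ref{sec:map} the compact case of Theorem~\ref{thm:main} is
reduced to four lemmas. Paths can be lifted under the regularized map as long
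as the polyhedra become neither long nor flat (Lemma~\ref{lem:cover}). Two
non-isometric polyhedra with the same angles give two points in one fiber
(Lemma~\ref{lem:start}). Along a suitable path, both lifts have bounded
diameter (Lemma~\ref{lem:diam}) and volume bounded below
(Lemma~\ref{lem:vol}). The path ends where Andreev's theorem leaves room for
only one lift. Sections~\ref{sec:cover}--\ref{sec:vol} contain the proofs of
these lemmas, and Section~\ref{sec:ideal} deals with ideal vertices.

\subsection{Weighted Delaunay tessellations and hyperbolic polyhedra}
\label{sec:delaunay}

Let $x_i\in\R^2$ be finitely many sites with weights $w_i\in\R$. Their
\emph{weighted Delaunay tessellation} is the projection of the lower convex
hull of the points $(x_i,|x_i|^2-w_i)$. We assume that every site is a vertex
of it, and that every site on the boundary is a corner of the tessellated
polygon. We call the tessellation \emph{proper} if, for $i\ne j$,
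\[
|x_i-x_j|>\sqrt{w_i}+\sqrt{w_j}\ \text{ when } w_i,w_j>0,\qquad
|x_i-x_j|^2>w_i-w_j\ \text{ when } w_i>0\ge w_j .
\]
There is no condition on two sites of non-positive weight. Each face has a
face-circle, with respect to which each of its vertices $x_i$ has power $w_i$.
As in \cite{Spr}, the intersection angle at an edge is the angle between the
two face-circles, or between a face-circle and the boundary line.

Regard the paraboloid $x_3=|x|^2$ as the absolute of the projective model of
$\HH$. The lifted sites and the point at infinity of the paraboloid span a
convex polytope. Its dihedral angles are given by the intersection and boundary
angles. The vertex $i$ is finite, ideal or hyperideal according as $w_i$ is
negative, zero or positive. This can be read off from the angles: the exterior
dihedral angles at the vertex sum to less than, exactly, or more than $2\pi$.

Properness says that the half-spaces cut off by the polar planes of the
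hyperideal vertices have disjoint closures and contain no other vertex.
Removing them leaves a polyhedron of finite volume whose new dihedral angles
are right angles. So Theorem~\ref{thm:main} applies. The isometry it provides
fixes the point at infinity and is therefore a similarity. This proves
Theorem~\ref{thm:delaunay}. The same argument applies to every polytope with
finite, ideal and hyperideal vertices that admits such a truncation. We do not
know whether properness can be dropped.

\subsection{Related work}

Theorem~\ref{thm:main} is due to Andreev~\cite{And,RHD} for non-obtuse
polyhedra and to Rivin~\cite{Riv} for ideal ones. For compact simple polyhedra
it is contained in the work of Rivin \& Hodgson~\cite{RH}. Bao \&
Bonahon~\cite{BB} treated polyhedra without finite vertices. Circle patterns
with cone singularities were studied further in \cite{Sch08,Dim,BDS}, always
with non-negative weights. The difficulty in the general case lies in the
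finite vertices of valence four or more, whose links are not determined by the
dihedral angles.

The closest earlier results are the infinitesimal rigidity theorem of Mazzeo \&
Montcouquiol~\cite{MM} and the local rigidity theorems of
Montcouquiol~\cite{Mon} and Weiss~\cite{Wei}. They concern compact polyhedra,
and we rely on them. Global rigidity is listed as open in \cite{Mon}.
Belletti~\cite{Bel} showed that it would follow from a volume conjecture for
polyhedra. In the sphere the statement is false~\cite{Sch00}.

For Euclidean polytopes, Stoker's conjecture says that the dihedral angles
determine the face angles. Wang \& Xie~\cite{WX} proved this with Dirac
operators. As reported in \cite{Win26}, Akopyan noticed that it also follows
from Winter's work~\cite{Win24} on Wachspress coordinates and Izmestiev's
matrix~\cite{Izm10}. Section~\ref{sec:vol} adapts Winter's comparison argument
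to cones in Minkowski space. The identity~\eqref{eq:identity} is a hyperbolic
counterpart of a computation in \cite{Win26}. Lemma~\ref{lem:shar} is a dual
form of Sharafutdinov's retraction~\cite{Sha}, and the degeneration to a
tetrahedron in Lemma~\ref{lem:stable} goes back to Benz\'ecri~\cite{Ben}. The
regularization is in the spirit of interior point methods.

\section{Compact hyperbolic polyhedra}
\label{sec:basics}

Until Section~\ref{sec:ideal}, polyhedra are compact and convex, have interior
points, and have labeled faces.

\subsection{Basic definitions}

We use the hyperboloid model in $\R^{3,1}$, with the form $\ip{\cdot}{\cdot}$
of signature $(+++-)$. A polyhedron is given by inequalities
$\ip{\xi}{n_f}\le0$, where $n_f$ is the outer unit normal of the face $f$. An
edge $e=fg$ has a length $l_e$ and an exterior dihedral angle
$\theta_e\in(0,\pi)$, with $\cos\theta_e=\ip{n_f}{n_g}$. Its outer conormal in
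$f$ is $\nu_{fg}=(n_g-\cos\theta_e\,n_f)/\sin\theta_e$. Since $\Delta\xi=2\xi$
on a hyperbolic plane, the divergence theorem gives
\begin{equation}\label{eq:balance}
\sum_g l_{fg}\,\nu_{fg}=2\int_f\xi\,dA .
\end{equation}

The \emph{Gauss image} $G(P)$ is the set of outer unit normals of all support
planes of $P$. It is a cell complex dual to $\partial P$. It has a \emph{node}
for each face, an \emph{arc} of length $\theta_e$ for each edge, and a
\emph{cell} for each vertex. The cells are convex spherical polygons, each
contained in an open hemisphere and of perimeter less than $2\pi$. We use the
same names for dual objects.

A \emph{variation} of $P$ is a family of vectors $\dot n_f\perp n_f$. It
changes the angles by
\begin{equation}\label{eq:dtheta}
\dot\theta_{fg}=-\ip{\nu_{fg}}{\dot n_f}-\ip{\nu_{gf}}{\dot n_g}.
\end{equation}
It is \emph{trivial} if it comes from an infinitesimal isometry. It is a
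\emph{flex} if $\dot\theta_e=0$ for all edges. It is a \emph{deformation} if
the planes at each vertex remain concurrent to first order. A flex need not be
a deformation.

\subsection{Known results}

\begin{itemize}
\item[(A)] \cite{RH} The cone angle of $G(P)$ at a node $f$ is $2\pi$ plus the
area of $f$, and all closed geodesics in $G(P)$ are longer than $2\pi$. Hence
$G(P)$ is a CAT(1) space~\cite{BH}. In particular, an arc is the only shortest
path between its ends.
\item[(B)] (Legendre, Steinitz; see \cite{RG,RSZ}.) The polytopes of a given
combinatorial type with $k$ edges form a manifold of dimension $k+6$, whose
tangent vectors are the deformations. It is connected up to reflection. By
shrinking in the Klein model, the same holds for those contained in $\HH$.
\item[(C)] Triangulate the cells of $G(P)$ by diagonals. The map
$\dot n\mapsto(\dot\theta_e)$, where $e$ runs over the arcs and the diagonals,
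is onto, and its kernel consists of the trivial variations. This is the
Dehn--Alexandrov theorem \cite[Ch.~10]{Ale} for the polar polytope, combined
with the projective invariance of infinitesimal rigidity~\cite{Izm17}.
\item[(D)] \cite{MM,Mon,Wei} A flex that is also a deformation is trivial.
Hence the dihedral angles are local coordinates on the space of polyhedra of a
given type modulo isometries.
\item[(E)] (A case of Andreev's theorem \cite{And,RHD}.) Let $T$ be a
simplicial sphere with more than four nodes in which every $3$-cycle bounds a
triangle. Up to isometry there is exactly one polyhedron with Gauss image of
type $T$ and all $\theta_e=3\pi/5$.
\end{itemize}

\subsection{Degenerate polyhedra}

Consider a sequence of polyhedra of one combinatorial type whose vertices and
normals converge, and suppose that the limit set $R$ has interior points. We
call the collection $K$ of limit vertices and normals a \emph{degenerate
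polyhedron} with \emph{body} $R$. Its faces are polygons, segments or points,
and they cover $\partial R$. Its edges have lengths $l_e\ge0$ and angles
$\theta_e\in[0,\pi)$. An edge is \emph{open} if $l_e>0$ and \emph{collapsed}
otherwise. If all open edges have positive angles, \eqref{eq:balance} remains
true.

\begin{lemma}\label{lem:section}
For all but finitely many points $p$ on the open edges of $K$, the open edges
through $p$ are dual to a path $f_0,\dots,f_k$. The faces $f_0$ and $f_k$ are
polygons. The normals $n_{f_i}$ run monotonically from one end to the other of
the set of normals of $R$ at $p$, which is an arc or a point.

In particular, if all open edges have positive angles, then they lie in edges
of $R$, and each face of $R$ is a face of $K$.
\end{lemma}

\begin{proof}
Exclude the vertices of $K$ and the intersection points of non-collinear edges.
Cut the approximating polyhedra by a plane that passes through $p$, is
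transversal to the edge, meets the interior of $R$ and contains no vertex of
$K$. The sections are convex polygons. Their vertices that converge to $p$ are
consecutive, and the two sides adjacent to this group do not shrink to points.
This gives the path, and convexity gives the monotonicity. An open edge through
the interior of a face of $R$ has angle zero, which proves the last statement.
\end{proof}

In the situation of the last statement, we call the faces of $R$ the
\emph{principal} faces of $K$.

\section{A regularized angle map}
\label{sec:map}

Let $P$ and $P'$ be polyhedra whose Gauss images have the same type $N$ and the
same arc lengths $\theta_e$.

\subsection{The map}

Let $T$ be the barycentric subdivision of $N$, and let $E$ be its set of arcs.
The nodes of $T$ are the nodes $f$ of $N$, a node $m_e$ for each arc, and a
node $a_v$ for each cell. Its arcs are the \emph{half-arcs} $fm_e$ and the
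\emph{spokes}, which end at some $a_v$. Every $3$-cycle of $T$ bounds a
triangle.

Let $\cS$ be the space of isometry classes of polyhedra with Gauss image of
type $T$. It is a connected manifold of dimension $|E|$. Let $\cS(\delta,D)$ be
the subset where $\Vol\ge\delta$ and $\diam\le D$. For $\eps>0$ define
\[
\Psi_\eps:\cS\to\R_{>0}^E,\qquad
\Psi_\eps(K)=\big(\theta_e\,l_e^{-\eps}\big)_{e\in E}.
\]

\begin{definition}
Let $c\in\R_{>0}^E$. A \emph{$c$-solution} is a degenerate polyhedron of type
$T$ such that $\theta_e\le c_e$ for all edges, with equality for the open ones.
\end{definition}

The following observation is immediate from the definitions.
\begin{itemize}
\item[($*$)] If $\eps_j\to0$, $K_j\in\cS(\delta,D)$ and
$\Psi_{\eps_j}(K_j)\to c$, then a subsequence of $K_j$ converges, up to
isometries, to a $c$-solution.
\end{itemize}

\subsection{The path}
\label{sec:path}

For $R\in\{P,P'\}$ we draw $T$ in $G(R)$ with geodesic arcs. We put $m_e$ at
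the midpoint of $e$. We put $a_v$ at an interior point of the cell $v$ that is
closer than $\pi/2$ to all points of the cell. (Take a point near the center of
the smallest cap containing the cell.) Let $c^R\in\R_{>0}^E$ be the vector of
arc lengths. Choose $r<\pi/2$ larger than all spokes in both drawings. Let
$c^0$ be equal to $\theta_e/2$ on the halves of $e$ and to $r$ on the spokes.

In the Klein model, cut off each vertex $v$ of $R$ by a plane parallel to the
support plane $a_v$ at depth $t$. Then cut off what is left of each edge $e$ of
$R$ by a plane parallel to $m_e$ at depth $t^2$. For small $t$ this gives a
polyhedron $R_t\in\cS$, and $\theta(R_t)\to c^R$ as $t\to0$. The edges dual to
half-arcs converge to edges of $R$. Those dual to the spokes $a_vf$ and
$a_vm_e$ have lengths of order $t$ and $t^2$, respectively.

Let $P_*\in\cS$ be the polyhedron given by (E). We define a path $\cC$ in
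$(0,\pi)^E$. It runs straight from $c^0$ to $c^P$, then along $\theta(P_t)$ for
$0<t\le t_0$, and then along the angle vectors of a path in $\cS$ from
$P_{t_0}$ to $P_*$.

Each point $c$ of $\cC$ has a \emph{reference polyhedron} $X$. It is $P$ on the
first segment, and the polyhedron with angles $c$ used in the construction on
the rest. In each case $T$ is drawn in $G(X)$ so that every arc $e$ has length
at most $c_e$, with equality for the arcs in the $1$-skeleton of $G(X)$. The
reference polyhedron and the drawing depend continuously on the path parameter.

\subsection{The main lemmas}

\begin{lemma}\label{lem:cover}
Let $\delta,D>0$. If $\eps$ is small enough, then $d\Psi_\eps$ is invertible at
every point of $\cS(\delta,D)$, and the restriction of $\Psi_\eps$ to
$\cS(\delta,D)$ is proper.
\end{lemma}

So a path in $\R_{>0}^E$ has a unique lift from a given starting point, which
can be continued until it reaches $\Vol=\delta$ or $\diam=D$.

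\begin{lemma}\label{lem:start}
There are a sequence $\eps_j\to0$ and, for $R\in\{P,P'\}$, polyhedra
$K_j^R\in\cS$ with $\Psi_{\eps_j}(K_j^R)=c^0$, such that each face $f\in N$ of
$K_j^R$ converges to the face $f$ of $R$.
\end{lemma}

\begin{lemma}\label{lem:diam}
The diameters of the $c$-solutions with $c\in\cC$ are bounded.
\end{lemma}

\begin{lemma}\label{lem:vol}
For each $D$ there is a positive $\delta<\min(\Vol P,\Vol P')$ with the
following property. For large $j$, a $\Psi_{\eps_j}$-lift of an initial part of
$\cC$ that starts at $K_j^R$ and lies in $\cS(\delta,D)$ does not reach
$\Vol=\delta$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} for compact polyhedra]
Suppose that $P$ and $P'$ are not isometric as labeled polyhedra. Then
$K_j^P\ne K_j^{P'}$ for large $j$. Choose $D$ larger than $\diam P$, $\diam P'$
and the bound of Lemma~\ref{lem:diam}, and take $\delta$ from
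Lemma~\ref{lem:vol}. By ($*$), the lifts of $\cC$ starting at $K_j^P$ and
$K_j^{P'}$ do not reach $\diam=D$ when $j$ is large. So both exist on all of
$\cC$, and their endpoints are different.

By ($*$), both endpoints subconverge to $c$-solutions with $c\equiv3\pi/5$.
Consider such a solution. The arcs of the Gauss image of its body are shorter
than $\pi$, so by Lemma~\ref{lem:section} each is a single arc of $T$. The
cells have perimeter less than $2\pi$, so they are triangles, and therefore
triangles of $T$. Thus the Gauss image is a sphere that is a subcomplex of $T$,
and it equals $T$. By (E) the solution is $P_*$.

Near $P_*$, the maps $\Psi_\eps$ converge in $C^1$ to the angle map, which is a
local diffeomorphism. So they are injective on a fixed neighborhood of $P_*$
for small $\eps$. This is a contradiction.
\end{proof}

\section{Proof of Lemma~\ref{lem:cover}}
\label{sec:cover}

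\subsection{A quadratic form}

For $\xi\in\HH$ the form $|z|_\xi^2=\ip zz+2\ip z\xi^2$ on $\R^{3,1}$ is
positive definite. Let $\dot n$ be a variation of an arbitrary polyhedron $K$.
For an edge $e=fg$, let $z_e:[0,\theta_e]\to\R^{3,1}$ be the solution of
$z''+z=0$ with boundary values $\dot n_f$ and $\dot n_g$. Define
\[
Q_K(\dot n)=\sum_e\int_{\xi\in e}\int_0^{\theta_e}
\big(|z_e'|_\xi^2-|z_e|_\xi^2\big)\,d\varphi\,ds .
\]
For a scalar solution $y$ with boundary values $y_f,y_g$ one has
\begin{equation}\label{eq:scalar}
\int_0^{\theta}(y'^2-y^2)\,d\varphi
=\frac{\cos\theta\,(y_f^2+y_g^2)-2y_fy_g}{\sin\theta}.
\end{equation}

Triangulate the cells of $G(K)$ and regard the diagonals as edges of length
zero. When the planes are perturbed, the three planes of each triangle still
meet in a point. So the signed edge lengths are smooth functions of the
normals, and \eqref{eq:balance} persists. For two variations $\dot n$ and
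$\hat n$ we claim that
\begin{equation}\label{eq:identity}
\sum_e\hat\theta_e\,\dot l_e
=-Q_K(\hat n,\dot n)+\sum_e l_e\cot\theta_e\;\hat\theta_e\,\dot\theta_e .
\end{equation}
Differentiate \eqref{eq:balance} along $\dot n$, take the product with
$\hat n_f$, and sum over $f$. By \eqref{eq:dtheta} the left side gives
\[
\sum_{e=fg}\Big(-\hat\theta_e\dot l_e+l_e\cot\theta_e\,\hat\theta_e\dot\theta_e
+l_e\frac{\ip{\hat n_f}{\dot n_g}+\ip{\hat n_g}{\dot n_f}
-\cos\theta_e(\ip{\hat n_f}{\dot n_f}+\ip{\hat n_g}{\dot n_g})}{\sin\theta_e}\Big).
\]
For the right side put $y_f=\ip{\dot n_f}\xi$ and $\hat y_f=\ip{\hat n_f}\xi$.
The normal displacement of $f$ is orthogonal to $\hat n_f$ and leaves the area
element stationary. The side $fg$ moves outward in $f$ with speed
$(\cos\theta_e\,y_f-y_g)/\sin\theta_e$. So the right side gives
\[
2\sum_{e=fg}\int_e\frac{\cos\theta_e(\hat y_fy_f+\hat y_gy_g)
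-\hat y_fy_g-\hat y_gy_f}{\sin\theta_e}\,ds .
\]
Now \eqref{eq:identity} follows from \eqref{eq:scalar}. In particular, trivial
variations lie in the kernel of $Q_K$.

\subsection{Stability}

Call a polyhedron \emph{stable} if $Q$ is positive on its non-trivial flexes.
The next estimate is uniform although edges and faces may collapse.

\begin{lemma}\label{lem:uniform}
Let $K_j$ be polyhedra of one combinatorial type that converge to a stable
polyhedron $R$. Then there is a constant $C$ such that, for large $j$ and all
variations of $K_j$,
\[
Q_{K_j}(\dot n)\ge-C\sum_e\frac{l_e}{\theta_e}\,\dot\theta_e^2 .
\]
\end{lemma}

\begin{proof}
Otherwise, after passing to a subsequence, $K_j$ converges to a degenerate
polyhedron $K$ with body $R$, and there are variations of $K_j$ with
\begin{equation}\label{eq:bad}
Q_{K_j}(\dot n)+j\sum_e\frac{l_e}{\theta_e}\,\dot\theta_e^2<0 .
\end{equation}
Call a face \emph{large} if it has an edge that is open in $K$. Let $m$ be the
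maximum of $|\dot n_f|$ over the large faces, in a fixed Euclidean norm. In
each face of $R$ choose a two-dimensional face of $K$. After adding a trivial
variation, we may assume that the restriction of $\dot n$ to the chosen faces
is orthogonal, in this norm, to the restrictions of all trivial variations.

\smallskip\noindent\emph{Step 1. The collapsing edges contribute at least
$-o(1)\,m^2$ to $Q_{K_j}$.}
Consider the edges that collapse to one point $p\in\partial R$. Their arcs
converge into the set of normals of $R$ at $p$. There is a vector $a\perp p$
with $\ip na\ge2$ on this set. Let $\bar z$ be the projection of $z$ to
$p^\perp$, and put
\[
q(z)=\ip za-|\bar z|+\ip zp .
\]
Along each of these arcs, $q$ lies between positive constants and has bounded
derivative. Moreover $q''+q=-1+o(1)$, because linear functions satisfy
$y''+y=0$ and the arcs are nearly orthogonal to $p$.

Let $y$ be a coordinate of the functions $z_e$ in a $|\cdot|_p$-orthonormal
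basis. On each arc,
\[
\int(y'^2-y^2)=\int q^2\Big(\frac yq\Big)'^{\,2}-\int\frac{q''+q}{q}\,y^2
+\Big[\frac{q'}{q}\,y^2\Big]_0^{\theta_e}.
\]
Multiply by $l_e$ and sum. The boundary terms at large faces are $o(1)m^2$. A
face $f$ that is not large collapses to $p$. By \eqref{eq:balance}, its
boundary terms add up to
\[
-\frac{y_f^2}{q(n_f)}\;dq_{n_f}\Big(2\int_f\xi\,dA\Big).
\]
This is non-negative, since $dq_{n_f}(\xi)\to-1$ for $\xi\in f$. Hence
$\sum l_e\int(y'^2-y^2)\ge\kappa\sum l_e\int y^2-o(1)m^2$ for some $\kappa>0$.
With a smaller $\kappa$ it follows that
\[
\sum l_e\int(y'^2-y^2)\ge\kappa\sum l_e\int(y'^2+y^2)-o(1)m^2 .
\]
Sum over the four coordinates. On these edges
$|\cdot|_\xi^2=(1+o(1))|\cdot|_p^2$, and the resulting error is absorbed by the
first term on the right.

\smallskip\noindent\emph{Step 2.}
By Step~1 and \eqref{eq:bad}, $m\ne0$. Normalize $m=1$, and assume that
$\dot n_f$ converges for all large faces. The contribution of each open edge to
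$Q_{K_j}$ is bounded below. So \eqref{eq:bad} shows that $\dot\theta_e\to0$ on
the open edges, and that their total contribution is at most $o(1)$.

Suppose an open edge $fg$ has $\theta_{fg}\to0$. The bound
$\int|z'|^2\ge|\dot n_f-\dot n_g|^2/\theta_{fg}$ shows that $\dot n_f$ and
$\dot n_g$ have the same limit, and the edge contributes at least $-o(1)$. By
Lemma~\ref{lem:section}, all two-dimensional faces of $K$ in a face $F$ of $R$
therefore have the same limit $\dot n_F$. These vectors form a variation of
$R$.

At a general point $\xi$ of an edge $FF'$ of $R$, the path of
Lemma~\ref{lem:section} subdivides the arc $FF'$. The limits of the $z_e$ along
this path form a continuous function $z_\xi$ on the arc, with boundary values
$\dot n_F$ and $\dot n_{F'}$. The expressions \eqref{eq:dtheta} telescope along
the path, so $(\dot n_F)$ is a flex of $R$. On an interval of length less than
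$\pi$, the solution of $z''+z=0$ is the only minimizer of
$\int(|z'|_\xi^2-|z|_\xi^2)$ with given boundary values. Therefore
\[
0\ge\sum_{FF'}\int_{\xi\in FF'}\int\big(|z_\xi'|_\xi^2-|z_\xi|_\xi^2\big)
\ge Q_R(\dot n_F).
\]
Since $R$ is stable, $(\dot n_F)$ is trivial. By our normalization it is zero.
Then $z_\xi=0$ for almost all $\xi$. Every large face occurs in one of the
paths of Lemma~\ref{lem:section}, so all large faces have limit zero. This
contradicts $m=1$.
\end{proof}

\begin{lemma}\label{lem:stable}
Every polyhedron is stable.
\end{lemma}

\begin{proof}
Suppose a flex $\dot n$ is $Q$-orthogonal to all flexes $\hat n$. By
\eqref{eq:identity}, $\sum\hat\theta_e\dot l_e=0$, where the sum is over the
diagonals. By (C) these $\hat\theta_e$ are arbitrary, so $\dot l_e=0$ for all
diagonals. Thus $\dot n$ is a deformation, and it is trivial by (D). So $Q$ is
non-degenerate on the flexes modulo trivial variations. By (C) this space has
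constant dimension within a combinatorial type. By (B) the signature is
constant, too. It remains to find one polyhedron of each type for which $Q\ge0$
on the flexes.

Given a polyhedron, choose a vertex, an edge and a face that are mutually
incident. Take a basis $b_0,\dots,b_3$ of $\R^4$ consisting of relatively
interior points of the vertex, the edge, the face and the polyhedron. The
functionals $-\ip{\cdot}{n_f}$ have non-negative coefficients in the dual
basis, and each of $0,1,2,3$ occurs as the index of the first non-zero
coefficient. Multiply the $i$th coefficients by $t^i$ and let $t\to0$. This
gives projective images of the polyhedron that converge to a tetrahedron, which
we may place in $\HH$. By (C) a tetrahedron has only trivial flexes, so it is
stable. Now apply Lemma~\ref{lem:uniform}.
\end{proof}

\subsection{Invertibility}

By Lemmas~\ref{lem:uniform} and~\ref{lem:stable} and compactness, the
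inequality of Lemma~\ref{lem:uniform} holds on $\cS(\delta,D)$ with a single
constant $C$. If $\dot n$ is in the kernel of $d\Psi_\eps$, then
$\dot\theta_e/\theta_e=\eps\,\dot l_e/l_e$. Using \eqref{eq:identity} and
$\cot\theta\le1/\theta$ we get
\[
\frac1\eps\sum_e\frac{l_e}{\theta_e}\dot\theta_e^2=\sum_e\dot\theta_e\dot l_e
\le(C+1)\sum_e\frac{l_e}{\theta_e}\dot\theta_e^2 .
\]
For $\eps<1/(C+1)$ this forces $\dot\theta=0$, and $\dot n$ is trivial by (C).

\subsection{Properness}

Let $K_j\in\cS(\delta,D)$ and $\Psi_\eps(K_j)\to c\in\R_{>0}^E$. A subsequence
converges to a degenerate polyhedron $K$ with body $R$ and
$\theta_e=c_el_e^\eps$. So an edge of $K$ is open if and only if its angle is
positive. We have to show that $R\in\cS$.

Let $f$ be a principal face and let $g\ne f$ have the same normal. By
Lemma~\ref{lem:section}, $g$ has no open edge. So all its angles vanish, and
all its neighbors have this normal, too. Since the graph of $T$ remains
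connected when $f$ is removed, this is impossible.

A cell of $G(R)$ is covered by limits of triangles of $G(K_j)$, and one of
these has positive area. Its three sides have positive length. So they are dual
to open edges and lie in the $1$-skeleton of $G(R)$. Hence this triangle is the
whole cell, and by the previous paragraph its nodes are principal faces. Thus
$G(R)$ is a subcomplex of $T$, and it equals $T$. This completes the proof of
Lemma~\ref{lem:cover}.

\section{Proof of Lemma~\ref{lem:start}}

Fix $\kappa>0$ so small that $e^{2\kappa}c^R_e<r$ for all spokes and both
$R\in\{P,P'\}$. Put $\eps=\kappa/|\log t|$. As $t\to0$, the vector
$\Psi_\eps(R_t)$ converges to a vector $c^*$. It agrees with $c^0$ on the
half-arcs, and equals $e^\kappa c^R_e$ or $e^{2\kappa}c^R_e$ on the spokes. So
every $c$ in the segment $[c^*,c^0]$ satisfies $c_e^R<c_e<\pi/2$ on the spokes.

For a possibly degenerate polyhedron $K$ of type $T$, let $\Delta(K)$ be the
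largest Hausdorff distance between a face $f\in N$ of $K$ and the face $f$ of
$R$, minimized over all isometric positions of $K$.

\begin{claim*}
There is a $\beta>0$ such that no $c$-solution with $c\in[c^*,c^0]$ has
$0<\Delta\le\beta$.
\end{claim*}

\begin{proof}
Let $K_i$ be such solutions with $\Delta(K_i)\to0$. We may assume that they
converge to a $c$-solution $K$ with body $R$, whose principal faces are the
$f\in N$. At a general point of an edge $e=fg$ of $R$, Lemma~\ref{lem:section}
gives a path in $T$ from $f$ to $g$ of $c$-length $\theta_e$. Drawn in $G(R)$,
this path has length at most $\theta_e$. By (A) it is the path $f\,m_e\,g$. So
all spokes are collapsed in $K$, the face $a_v$ is the point $v$, and the
normal of $m_e$ is the midpoint of the arc $e$.

Suppose the face $a_v$ of $K_i$ has positive perimeter for infinitely many $i$.
Divide \eqref{eq:balance} by the perimeter and pass to the limit. Since the
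face shrinks to a point, we obtain
\[
\sum_g\mu_g\,(n_g-\cos c_{a_vg}\;n)=0
\]
with $\mu_g\ge0$, not all zero. Here $n$ is the normal of the face $a_v$ of
$K$, which lies in the cell $v$. Let $a$ be the position of $a_v$ in the
drawing. Then $\ip{n_g}a=\cos c^R_{a_vg}>\cos c_{a_vg}>0$ and $\ip na\le1$. So
the product of the sum with $a$ is positive, a contradiction.

Thus for large $i$ the faces $a_v$ of $K_i$ are points, and the faces $m_e$ are
segments between them. The body of $K_i$ has type $N$ and angles $\theta_e$,
and it is close to $R$. By (D) it is isometric to $R$, so $\Delta(K_i)=0$.
\end{proof}

If $\beta$ is small, the set $\Delta\le\beta$ lies in the interior of some
$\cS(\delta,D)$. Lift the segment from $\Psi_\eps(R_t)$ to $c^0$, starting at
$R_t$. Let $0<\beta'\le\beta$. By ($*$) and the Claim, the lift does not reach
$\Delta=\beta'$ when $t$ is small. So it exists on the whole segment, and
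$\Delta$ tends to zero at its endpoint. Since $\eps$ does not depend on $R$,
this proves Lemma~\ref{lem:start}.

\section{Proof of Lemma~\ref{lem:diam}}
\label{sec:diam}

\subsection{Mapping a Gauss image to the round sphere}

Write $n=(\bar n,n^0)$ for the space and time parts of a vector.

\begin{lemma}\label{lem:shar}
Let $B\subset\HH$ be a smooth convex body with positive curvature in the Klein
model, containing the ball of radius $\varrho>0$ about the origin in its
interior. There is a homeomorphism $\sigma:G(B)\to S^2$, depending continuously
on $B$, such that
\[
1-\ip{\sigma(n)}{\sigma(n')}\le\frac{1-\ip n{n'}}{\cosh^2\varrho},
\qquad
|\cosh\varrho\;\sigma(n)-\bar n|\le n^0 .
\]
\end{lemma}

\begin{proof}
Shrink $B$ to the ball by Minkowski combinations in the Klein model. The Gauss
images foliate a shell in de Sitter space. The normal to a leaf at $n$ is the
point $\xi$ where the support plane $n$ touches the body. Follow the orthogonal
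trajectories, $\dot n=-y\xi$ with $y>0$. For two trajectories,
\[
\tfrac{d}{dt}\ip n{n'}=-y\ip\xi{n'}-y'\ip{\xi'}n\ge0 ,
\]
and along each of them $|\dot{\bar n}|\le-\dot n^0$. The trajectory of $n$ ends
at a point $(\cosh\varrho\;\sigma(n),\sinh\varrho)$. This defines $\sigma$ and
gives both inequalities.
\end{proof}

To apply the lemma to a polyhedron, we mollify its support function in the
Klein model, add a small constant, and identify parallel support planes. The
inequalities then hold up to an arbitrarily small error.

\subsection{Long polyhedra}

Suppose Lemma~\ref{lem:diam} fails. Then there are $c\in\cC$ and $K_j\in\cS$
with $\diam K_j\to\infty$, such that $\theta_e\le c_e+o(1)$ for all edges and
$\theta_e=c_e+o(1)$ for the edges of length at least $1$.

Project the vertices of $K_j$ orthogonally to a longest diagonal. Their number
is fixed, so there is a point on this diagonal whose distance from all the
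projections tends to infinity. Make this point the origin of the Klein model,
and the diagonal vertical. Then the vertices converge to the two poles. The
equatorial plane cuts $K_j$ in a convex polygon that shrinks to the origin.

The faces that meet this plane form a simple cycle $\gamma$ in $T$, which we
may assume independent of $j$. The edges dual to $\gamma$ converge to the whole
vertical axis. So the normals along $\gamma$ converge to horizontal unit
vectors with $n^0=0$, which go around the circle once, monotonically.
Lemma~\ref{lem:shar} yields in the limit unit vectors $u_f\in S^2$, one for
each node of $T$, such that:
\begin{itemize}
\item[(i)] $\angle(u_f,u_g)\le c_{fg}$ for all arcs $fg$ of $T$;
\item[(ii)] $\gamma$ has $c$-length $2\pi$, and $u$ maps it isometrically onto
a great circle.
\end{itemize}
We will show that this is incompatible with the reference polyhedron $X$ of
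$c$. Let $d$ be the distance in $G=G(X)$. Drawn in $G$, the cycle $\gamma$ is a
simple closed curve of length at most $2\pi$. By (ii),
\begin{equation}\label{eq:bdry}
\ip{u_i}{u_k}\le\cos d(i,k)\qquad\text{for all nodes $i,k$ of $\gamma$.}
\end{equation}

\subsection{A small disk}

For $z\in G$ put $p_z=\cos\min(d(z,\cdot),\pi)$. Since $G$ is CAT(1),
$p_z''+p_z\le0$ along geodesics.

By (A), $\gamma$ is not a closed geodesic. So there are points $x_1,x_2$ that
bisect $\gamma$ and have $d(x_1,x_2)<\pi$. Let $o$ be the midpoint of the
shortest path between them. For $x\in\gamma$ we have
$d(x,x_1)+d(x,x_2)\le\pi$, and therefore
\[
p_x(o)\ge\frac{p_x(x_1)+p_x(x_2)}{2\cos(d(x_1,x_2)/2)}\ge0 .
\]
Thus $\gamma$ lies in the closed ball of radius $\pi/2$ about $o$. It is
contractible in this ball, so the ball contains one of the two disks bounded by
$\gamma$. Call this disk $U$.

Let $H$ be the graph formed by the part of the $1$-skeleton of $G$ inside $U$.
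Its vertices are the set $I$ of nodes of $G$ in the interior of $U$, together
with the nodes of $\gamma$. Its edges are the arcs of $G$, or halves of such
arcs, that run through the interior of $U$. For an edge $fg$ of $H$, let
$\theta_{fg}$ be its length, which equals its $c$-length. Let $l_{fg}$ be the
length of the corresponding edge of $X$.

The graph $H$ has an edge. Otherwise $\gamma$ lies in one closed cell of $G$.
If $X\in\cS$, then $\gamma$ is the boundary of that cell and has $c$-length
less than $2\pi$. If $X=P$, then by (i) all its nodes are mapped to within
$r<\pi/2$ of some $u_{a_v}$. Both contradict (ii).

No edge of $H$ has both ends on $\gamma$. Indeed, such an edge is strictly
shorter than both parts of $\gamma$ between its ends, contrary to (i) and (ii).
Hence $I$ is not empty, and some vertex in $I$ is adjacent to $\gamma$.

\subsection{A maximum principle}

For functions $y$ on the vertices of $H$ define
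\[
(Ly)_f=\sum_{fg\in H}\frac{l_{fg}}{\sin\theta_{fg}}\,(\cos\theta_{fg}\;y_f-y_g).
\]
The matrix $L$ is symmetric, and its off-diagonal entries are non-positive.
Edges of $H$ are shortest paths, so $(Lp_f)_f=0$ for every vertex $f$. We claim
that
\begin{equation}\label{eq:super}
(Lp_z)_f>0\qquad\text{if $f\in I$ and $0<d(z,f)<\pi$.}
\end{equation}
Let $\alpha_g\in[0,\pi]$ be the angle at $f$ between the directions to $z$ and
to $g$. The inequality $p_z''+p_z\le0$ gives
\[
(Lp_z)_f\ge-\sin d(z,f)\sum_g l_{fg}\cos\alpha_g .
\]
By Reshetnyak's majorization theorem~\cite{Res}, there is a convex Euclidean
polygon with the same side lengths as the face $f$ of $X$ and with diagonals at
least as long. Its exterior angles are then strictly smaller than those of the
face. The latter are the angles between consecutive arcs at the node $f$. So we
can contract the circle of directions at $f$ onto the unit circle, sending the
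arcs to the outer normals $\mathbf e_g$ of the Euclidean polygon. If
$\mathbf e$ is the image of the direction to $z$, then
$\cos\alpha_g\le\mathbf e\cdot\mathbf e_g$, with strict inequality for some
$g$. Since $\sum l_{fg}\mathbf e_g=0$, this proves \eqref{eq:super}.

We have $p_o\ge0$ on $U$. So \eqref{eq:super} implies $p_o>0$ on $I$. Let
$L_{II}$ be the principal submatrix belonging to $I$. The vector
$L_{II}(p_o|_I)$ is non-negative, and it is positive at every $f\ne o$. Hence
each irreducible block of $L_{II}$ is positive definite with non-negative
inverse, with the possible exception of a block $\{o\}$.

Such a block is positive as well, unless all arcs at $o$ have length $\pi/2$
and end on $\gamma$. In that case the ends of two consecutive arcs span an
isosceles triangle with $o$, and their distance is the angle between the arcs.
The ends lie on $\gamma$ in cyclic order. So $\gamma$ would be at least as long
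as the cone angle at $o$, which exceeds $2\pi$. Thus there is no exception.

Let $M=L_{\gamma\gamma}-L_{\gamma I}L_{II}^{-1}L_{I\gamma}$. Its off-diagonal
entries are non-positive, and $y\cdot Ly\ge y|_\gamma\cdot My|_\gamma$ for all
$y$. Apply this to the three coordinates of $u$. By (i) and \eqref{eq:bdry},
\[
0\ge2\sum_{fg\in H}\frac{l_{fg}}{\sin\theta_{fg}}
\big(\cos\theta_{fg}-\ip{u_f}{u_g}\big)
\ge\sum_{i,k\in\gamma}M_{ik}\ip{u_i}{u_k}
\ge\sum_{i,k\in\gamma}M_{ik}\,p_i(k).
\]
On the other hand, $(Lp_i)_i=0$ gives
\[
\sum_{k\in\gamma}M_{ik}\,p_i(k)
=\big(-L_{\gamma I}L_{II}^{-1}(Lp_i)|_I\big)_i .
\]
For $f\in I$ we have $0<d(i,f)<\pi$, because $p_o(f)>0$. By \eqref{eq:super}
the last expression is non-negative, and it is positive if $i$ has a neighbor
in $I$. This contradiction proves Lemma~\ref{lem:diam}.

\section{Proof of Lemma~\ref{lem:vol}}
\label{sec:vol}

Place the reference polyhedra so that they move continuously and contain a
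fixed ball about the origin in their interiors. Apply Lemma~\ref{lem:shar} to
close smooth approximations of them. We obtain a constant $\kappa>0$ and unit
vectors $u_f=\sigma(n_f)\in S^2$, depending continuously on the parameter of
$\cC$, such that
\begin{equation}\label{eq:margin}
\ip{u_f}{u_g}\ge\cos c_{fg}+\kappa\qquad\text{for all arcs $fg$ of $T$.}
\end{equation}
At the initial point $c^0$, the map $\sigma$ sends each cell $v$ of $G(P)$ into
the open hemisphere about $u_{a_v}$.

\subsection{An inequality of Brunn--Minkowski type}

Let $K\in\cS$, and let $x\in\R^{3,1}$ be such that $W=-\ip x\cdot$ is positive
on $K$. Define
\[
\Phi(y)=\int_{\{\xi\in\R^{3,1}\,:\,\ip\xi{n_f}\le y_f\text{ for all }f\}}
e^{\ip x\xi}\,d\xi .
\]
For $s\ge C|y|$, the slice $W=s$ of the domain of integration is a simple
polytope of the same type as $K$, whose volume is a cubic form in $(s,y)$. The
rest of the domain contributes $O(|y|^4)$. So $\Phi$ has a Taylor expansion of
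order two at $y=0$. In polar coordinates one finds the value and the
derivatives
\[
\Phi=6\int_KW^{-4},\qquad\Phi_f=2\int_fW^{-3},\qquad
\Phi_{fg}=\frac1{\sin\theta_{fg}}\int_{fg}W^{-2},
\]
where $f\ne g$ are adjacent. The other mixed derivatives vanish. For
$y_f=\ip b{n_f}$ the domain is translated by $b$, and $\Phi$ is multiplied by
$e^{\ip xb}$. Hence
\begin{equation}\label{eq:translate}
\sum_f\Phi_fn_f=\Phi x,\qquad\sum_{f,g}\Phi_{fg}\ip{n_f}{n_g}=\Phi\ip xx .
\end{equation}
By Pr\'ekopa's theorem~\cite{Pre}, $\log\Phi(y)$ is concave. So
$\Phi\sum\Phi_{fg}y_fy_g\le(\sum\Phi_fy_f)^2$ for all $y$. Apply this to the
coordinates of $u$, and use the second equation in \eqref{eq:translate}. The
diagonal terms cancel. With $\phi_K(x)=\sum_f\Phi_fu_f\in\R^3$ we obtain
\begin{equation}\label{eq:BM}
\frac{|\phi_K(x)|^2}{\Phi}\ge\Phi\ip xx+2S,\qquad
S=\sum_{e=fg}\frac{\ip{u_f}{u_g}-\cos\theta_e}{\sin\theta_e}\int_eW^{-2}.
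\end{equation}

\subsection{The volume bound}

Let $K\in\cS(\delta,D)$ with $\Psi_\eps(K)=c\in\cC$, and let $x$ lie in the
closed future cone. Then $W_0\le W\le e^DW_0$ on $K$, where $W_0=\min_KW$.

By \eqref{eq:margin}, an edge with $\theta_e\ge c_e-\kappa/2$ contributes at
least $\frac\kappa2e^{-2D}W_0^{-2}l_e$ to $S$. The other edges have
$l_e=(\theta_e/c_e)^{1/\eps}$, so for them $l_e/\sin\theta_e\to0$ uniformly as
$\eps\to0$. The sum of all edge lengths is at least $\diam K$. If $\eps$ is
small enough, depending on $\delta$ and $D$, it follows that
\[
S\ge\tfrac\kappa4\,e^{-2D}\,W_0^{-2}\diam K .
\]
By \eqref{eq:BM}, $\phi_K$ has no zero on the light cone. So its restriction to
the sphere at infinity has a degree, and this degree is constant along a lift
of $\cC$ in $\cS(\delta,D)$.

Suppose the degree is not zero. Then $\phi_K(x)=0$ for some $x\in\HH$. There
$W_0\ge1$, and \eqref{eq:BM} gives $2S\le\Phi\le6W_0^{-2}\Vol K$. Hence
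\[
\Vol K\ge\tfrac{\kappa}{12}\,e^{-2D}\diam K .
\]
Since also $\Vol K\le C_D(\diam K)^3$, this bounds $\Vol K$ below by a positive
constant that depends only on $\kappa$ and $D$. Take $\delta$ smaller than this
constant, $\Vol P$ and $\Vol P'$.

\subsection{The degree}

It remains to show that the degree is not zero at $K_j^R$. As $j\to\infty$, the
maps $\phi_{K_j^R}$ converge on the sphere at infinity to
$\phi_R=\sum_{f\in N}\Phi_fu_f$, where $\Phi_f$ now refers to the faces of $R$.

The rays of vectors $x$ with $W>0$ on $R$ form the interior of a convex
polytope $\Omega$ with vertices $n_f$, and this interior contains the closed
Klein ball. Apply \eqref{eq:BM} to $R_t$ and let $t\to0$. The spokes disappear
from $S$, and the half-arcs contribute positive terms by \eqref{eq:margin}. So
$\phi_R$ has no zero in the interior of $\Omega$ outside the open ball. We may
therefore compute the degree on a sphere close to $\partial\Omega$.

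Let $x$ approach a point of the facet of $\Omega$ that is dual to a vertex $v$.
Taking the product of the first equation in \eqref{eq:translate} with $v$, we
see that the faces not containing $v$ carry a vanishing share of $\sum\Phi_f$.
So $\ip{\phi_R(x)}{u_{a_v}}>0$ near this facet. Let
$\chi:\partial\Omega\to G(P)$ be a homeomorphism that takes each facet to the
corresponding cell. Then $\ip{\sigma\circ\chi}{u_{a_v}}>0$ on the same facet.
Thus $\phi_R$ and $\sigma\circ\chi$ are homotopic as maps to $\R^3\setminus0$,
and the degree is $\pm1$. This proves Lemma~\ref{lem:vol}, and with it the
compact case of Theorem~\ref{thm:main}.

\section{Ideal vertices}
\label{sec:ideal}

We now allow ideal vertices. The first task is to extend (D).

\begin{lemma}\label{lem:cusp}
For a polyhedron $P$ of finite volume, a flex that is also a deformation is
trivial.
\end{lemma}

\begin{proof}
Let $z$ be an ideal vertex, and call the faces at $z$ \emph{walls}. By the
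Gauss--Bonnet formula for the link, the angle sum at a nearly ideal vertex $v$
differs from $2\pi$ by a non-vanishing multiple of $\ip vv$. So $z$ remains
ideal to first order. Its link is a Euclidean polygon $\Lambda$ with outer
normals $\mathbf e_f$, support numbers $d_f>0$ and side lengths $b_f$. Up to a
trivial variation, the walls move by changing only the $d_f$. Dilations are
trivial, so we may assume that $\sum b_f\dot d_f=0$. By Minkowski's inequality
for mixed areas,
\begin{equation}\label{eq:mink}
\sum_f\dot b_f\dot d_f\le0 ,
\end{equation}
with equality only if $\Lambda$ is translated.

Suppose equality holds at all ideal vertices. Then the variation agrees with a
trivial one on the walls of each cusp. Cut off each cusp by a plane, and move
this plane by that trivial variation. By (D) the whole variation is trivial.

Now suppose that \eqref{eq:mink} is strict at some ideal vertex. We will
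construct a compact polyhedron that is not stable.

\smallskip\noindent\emph{Step 1. A roof.}
Choose coordinates in which $z=(0,0,1,1)$ and, up to a trivial variation,
\[
n_f=(\mathbf e_f,0,0)+\eta\,d_f\,z,\qquad \dot n_f=\eta\,\dot d_f\,z
\]
for the walls. Here $\eta\to0$ as the origin moves into the cusp. Magnify the
Klein model by $1/\eta$. The walls then lie in the planes
$\mathbf e_f\cdot x+\eta d_fx_3=d_f$, which converge to the sides of the prism
over $\Lambda$. Cut off the cusp by the lateral planes of the Euclidean pyramid
with base $\Lambda\times\{0\}$ and apex $(0,0,1)$. Let $\mathbf m_f$ be their
Euclidean unit normals. Doing this at every cusp, with the same small $\eta$,
gives a compact polyhedron $P_\eta$.

\smallskip\noindent\emph{Step 2. Extension of the flex.}
Vary the normals of the roof by $\eta(\dot{\mathbf m}_f,0)$, with
$\dot{\mathbf m}_f\perp\mathbf m_f$. Also replace $\dot d_f$ by
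$\dot d_f+\tau d_f$, which only changes the trivial variation that we split
off. The angles at the new edges and at new diagonals change by
$\eta\vartheta_e$. The $\vartheta_e$ are affine functions of
$(\dot{\mathbf m},\tau)$. As $\eta\to0$ they converge to the variations of the
Euclidean angles when $\mathbf m_f$ moves with velocity $\dot{\mathbf m}_f$ and
$\mathbf e_f$ tilts upward with velocity $\dot d_f+\tau d_f$.

Consider this Euclidean limit. Let $\ell_e$ be numbers on the new edges and
diagonals with $\sum_g\ell_{fg}\nu_{fg}=0$ at every face $f$ of the roof. Then
\eqref{eq:dtheta} gives
\begin{equation}\label{eq:roof}
\sum_e\ell_e\vartheta_e
=-\sum_{\text{walls }f}(\dot d_f+\tau d_f)\Big(\sum_g\ell_{fg}\nu_{fg}\Big)_3 .
\end{equation}
The faces of the roof are triangles. So if $\ell$ vanishes on the diagonals, it
is a multiple of the vector of edge lengths. For the edge lengths, the right
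side of \eqref{eq:roof} is $-\tau\sum b_fd_f$. Hence the map
$(\dot{\mathbf m},\tau)\mapsto(\vartheta_e)$, where $e$ runs over the new
edges, is onto, and its zeros have $\tau=0$. For small $\eta$ it therefore has
a zero that converges as $\eta\to0$, with $\tau\to0$. After adding back the
trivial variations, we have extended the given variation to a flex $\dot n$ of
$P_\eta$.

\smallskip\noindent\emph{Step 3. The sign of $Q$.}
By \eqref{eq:identity}, $Q_{P_\eta}(\dot n)=-\sum\dot\theta_e\dot l_e$. Only
the new diagonals contribute, since $\dot n$ is a deformation at the finite
vertices of $P$.

In the magnified picture the variation converges to a translation of the walls
with velocities $\dot d_f$, while the roof stays fixed. Let $\ell_e$ be the
resulting derivatives of the signed Euclidean lengths. Then
$\dot l_e=\eta(\ell_e+o(1))$. The faces of the roof remain closed polygons, so
\eqref{eq:roof} applies to $\ell$. At a wall $f$, the vertical component
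$(\sum_g\ell_{fg}\nu_{fg})_3$ is the derivative $\dot b_f$ of its width.
Therefore
\[
Q_{P_\eta}(\dot n)=\eta^2\sum_{\text{cusps}}\ \sum_f\dot b_f\dot d_f+o(\eta^2).
\]
This is negative for small $\eta$, contrary to Lemma~\ref{lem:stable}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Regard $P$ and $P'$ as polytopes in the Klein model. By (B) and
Lemma~\ref{lem:cusp}, the dihedral angles are local coordinates near $P'$ on
the space of all polytopes of this type modulo hyperbolic isometries.

Shrink $P$ slightly toward an interior point, so that it becomes compact. There
is a polytope close to $P'$ with the same angles as the shrunken one. It is
compact as well, because all its vertices have angle sum less than $2\pi$. By
the compact case the two are isometric. So their normals have the same Gram
matrix. In the limit, the normals of $P$ and $P'$ have the same Gram matrix,
and an isometry takes one family to the other.
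\end{proof}

\end{document}
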